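# Uniform bounded negativity for Shimura curves: a reverse Hodge index inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Möller and Toledo proved that a fixed Shimura surface carries only finitely many compact Shimura curves with self-intersection below a given bound. We prove a version that is uniform in the surface, with the sharp main term and a power saving. If $L$ is the log canonical class, every reduced geodesic curve with $L\cdot C\ge L^2$ satisfies
$$C^2=\frac{(L\cdot C)^2}{L^2}\Big(1+O\big((L^2/L\cdot C)^{\kappa}\big)\Big),$$
where $\kappa>0$ and the implied constant are absolute. This holds on compact quotients of the ball and the bidisc, and on toroidal compactifications. We also prove the analogue for divisors in higher dimension. No arithmeticity or spectral gap is assumed.

## 1. Introduction

### Setting

Fix $n\ge2$ and let $(\mathbb F,q)$ be $(\mathbb C,1)$ or $(\mathbb R,2)$. Let $\langle\,,\rangle$ be a Hermitian form of signature $(n,q)$ on $\mathbb F^{n+q}$, linear in the first variable. Let $G$ be the identity component of its projective isometry group. The symmetric space $\mathbb D$ of negative definite $q$-dimensional subspaces is the ball or a domain of type IV. For $n=2$ these are the ball and the bidisc.

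A positive line $v$ defines a totally geodesic divisor $\mathbb D_v=\{p\in\mathbb D:p\perp v\}$. For $u\ne v$, the divisors $\mathbb D_u$ and $\mathbb D_v$ meet exactly when $u,v$ span a positive definite plane, and they then meet transversally.

Let $\Gamma<G$ be a torsion-free lattice and $X=\Gamma\backslash\mathbb D$. A *geodesic divisor* is a nonempty reduced divisor $C\subset X$ of finite volume whose preimage is a locally finite union $\bigcup_{v\in S}\mathbb D_v$. It may be singular, reducible or noncompact. The Shimura curves of [MT] are of this form. Let $\omega$ be the invariant form representing $c_1(K_X)$, and put
$$\operatorname{vol}X=\int_X\omega^n,\qquad d=\int_C\omega^{n-1},\qquad \lambda=\frac d{\operatorname{vol}X}.$$
Let $I(C)$ be the mass on $X$ of the $\Gamma$-invariant measure $\sum_{u\ne v\in S}\omega^{n-2}|_{\mathbb D_u\cap\mathbb D_v}$, summed over ordered pairs. For $n=2$ this is $\sum_p m_p(m_p-1)$, where $m_p$ is the multiplicity of $C$ at $p$.

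By the *projective case* we mean either of the following.

* $X$ is compact. Then $\bar X=X$ and $\Delta=0$.
* $n=2$, $\Gamma$ is neat and irreducible, and $\bar X$ is any smooth projective toroidal compactification, with boundary $\Delta$.

Put $L=K_{\bar X}+\Delta$ and let $\bar C$ be the closure of $C$. Then $L^n=\operatorname{vol}X$ and $\bar C\cdot L^{n-1}=d$ by [Mum]; see [Mok] for nonarithmetic ball quotients.

### Previous results

Möller and Toledo [MT] proved the finiteness theorem quoted in the abstract. For curves with cusps they treat only the projection of $\bar C$ orthogonal to the boundary, and they leave open whether the theorem holds on $\bar X$. Koziarz and Maubon [KM] independently proved finiteness of negative totally geodesic curves, and of exceptional totally geodesic divisors, in compact quotients. Tayou and Tholozan [TT] generalized the underlying convergence of currents. These results are qualitative and concern a fixed $X$.

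Polynomial equidistribution rates are known for congruence quotients [EMV, EMMV] and for various arithmetic quotients [LMW, Lin]. They rely on a spectral gap, and their bounds involve more data than the ratio $\lambda$.

For the bidisc, Miyaoka's inequality [Miy] gives uniform bounds. Bauer et al. [BHK] proved $C^2\ge-6c_2(X)$ in the compact case, and Samol [Sam] obtained an analogue for Hilbert modular surfaces. In the compact case the same inequality gives $C^2\ge d^2/(4L^2)-3d/2$ for $d\ge2L^2$, which is a quarter of the true main term. For geodesic curves on compact ball quotients it gives no information.

For *nonarithmetic* ball quotients, Hu and Zhang [HZ] recently bounded the number of maximal totally geodesic subvarieties linearly in the volume. That result does not apply to Shimura varieties.

### New results

**Theorem 1.** *There are $A,\kappa>0$, depending only on $n$, such that the following holds for every $X$ and every geodesic divisor $C\subset X$ with $\lambda\ge1$.*

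*(a) $I(C)\ge(1-A\lambda^{-\kappa})\,d^2/\operatorname{vol}X$.*

*(b) In the projective case,*
$$(1-A\lambda^{-\kappa})\frac{(\bar C\cdot L^{n-1})^2}{L^n}\ \le\ \bar C^2\cdot L^{n-2}\ \le\ \frac{(\bar C\cdot L^{n-1})^2}{L^n}.$$

*(c) In the projective case, every smooth function $f$ on $X$ satisfies*
$$\Big|\frac1d\int_Cf\,\omega^{n-1}-\frac1{\operatorname{vol}X}\int_Xf\,\omega^n\Big|\le A\lambda^{-\kappa}\|f\|_{C^2}.$$

The upper bound in (b) is the Hodge index inequality. The lower bound says that it is nearly an equality.

**Corollary 2.** *There is $B$, depending only on $n$, with the following properties.*

*(a) In the projective case, $\bar C^2\cdot L^{n-2}\ge-B\,L^n$ for every geodesic divisor. If $d\ge B\,L^n$, then $\bar C^2\cdot L^{n-2}\ge d^2/(2L^n)$.*

*(b) Every smooth geodesic divisor, connected or not, has $d\le B\operatorname{vol}X$.*

*(c) On a neat Shimura surface not isogenous to a product, only finitely many Shimura curves, compact or not, have $\bar C^2$ below a given bound.*

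Thus on all compact ball quotient surfaces the negativity of a Shimura curve, and the genus of a smooth one, are at most an absolute constant times $c_2(X)$. To my knowledge no such bound was known, and Theorem 1 is new for the bidisc as well. Part (c) answers the question left open in [MT].

Taking preimages of a smooth compact example in finite covers shows that the linear dependence on the volume is optimal for reduced divisors. Lattices with torsion are handled by taking the reduced preimage of $C$ in a neat cover. We do not compute $A$ and $\kappa$, and we say nothing about curves that are not totally geodesic.

### Method

We view $S$ from a random point of $C$. It concentrates neither near points (§3) nor near linear subspaces (§4). In particular, few pairs of its members are almost asymptotic, which gives a power saving over the critical count in certain tubes (§5). An estimate valid for every lattice (§6) turns this saving into almost invariance under $G$ (§7). We then count intersections locally and apply Cauchy–Schwarz (§8).

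Section 3 uses Margulis functions as in [EM]. Section 4 is a quantitative relative of Furstenberg's proof of the Borel density theorem. Section 6 uses the Mautner phenomenon and local smoothing [BHS]. Passing from a dimension estimate to equidistribution is also the plan of [LMW].

**Conventions.** Implied constants depend only on $G$. So do the large constants $A$ and the small constants $c>0$, which may change from line to line. Constants with subscripts are fixed. Until the last step we assume that $\lambda$ exceeds a suitable constant.

## 2. The dual point set

Let $\mathcal V$ be the set of positive lines. Identify each with the $\langle\,,\rangle$-orthogonal projection onto it, and let $W$ be the real span of these projections. The group $G$ acts on $W$ by conjugation.

Fix an orthonormal basis whose first vector $e_0$ is positive. It determines a Euclidean norm $|\cdot|$, a Hilbert–Schmidt norm $\|\cdot\|$ on $W$, and a maximal compact subgroup $K$. Every $v\in\mathcal V$ has $\operatorname{tr}v=1$ and $\|v\|\ge1$. Let $\|g\|$ be the larger of the operator norms of $g^{\pm1}$ on $W$.

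Let $o=\mathbb Fe_0$, let $H$ be its stabilizer, and put $V=e_0^\perp$ and $D=\dim_{\mathbb R}V=\dim\mathcal V$. We represent elements of $H$ by matrices fixing $e_0$. Then $H$ acts on $V$, irreducibly over $\mathbb R$. Let $H_1\subset H$ be $SU(n-1,1)$ or $SO_0(n-1,2)$.

From the first positive and first negative basis vectors $e',e''$ of $V$, form the null vectors $e_\pm=(e'\pm e'')/\sqrt2$. Let $a_R\in H_1$ multiply $e_\pm$ by $R^{\pm1}$ and fix their orthogonal complement. Then $\|a_R\|\le R^2$ for $R\ge1$.

For $w\in V$ define $Y_w\in\mathfrak g$ by $Y_we_0=w$ and $Y_wy=-\langle y,w\rangle e_0$ for $y\in V$. Then $\mathfrak g=\mathfrak h\oplus\{Y_w\}$. Put $[w]=\exp(Y_w)o$. This is the line through $(\cos\theta)e_0+(\sin\theta/\theta)w$, where $\theta^2=\langle w,w\rangle$. Hence $w\mapsto[w]$ is $H$-equivariant, is a local diffeomorphism at $0$, and is injective on $\{\langle w,w\rangle\le1\}$. Moreover
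$$\operatorname{tr}(o\,[w])=\cos^2\sqrt{\langle w,w\rangle}.\tag{1}$$

Every $v\in\mathcal V$ equals $kb_to$, where $k\in K$, $b_t$ is a fixed one-parameter group of boosts, and $\|v\|=\cosh2t$. Choose such $g_v=kb_t$ measurably. Then $g_vo=v$ and $\|g_v\|\le2\|v\|$.

### Measures

Let $m$ be an invariant measure on $\mathcal V$. The current $\int[\mathbb D_v]\,dm(v)$ is invariant under $G$, and for the bidisc also under the exchange of the factors. It is therefore a multiple of $\omega$, and we normalize $m$ so that
$$\int_{\mathcal V}[\mathbb D_v]\,dm(v)=\omega.\tag{2}$$
This identity also holds after restriction to any $\mathbb D_u$. To see this, write $[\mathbb D_v]=dd^c\log|\ell_v|$ locally and restrict the averaged potential.

Give $Z=\Gamma\backslash G$ the Haar measure of total mass $\operatorname{vol}X$. For $z=\Gamma g$ put $S_z=g^{-1}S$, so that $S_{zg}=g^{-1}S_z$. The set $M=\{x\in Z:o\in S_x\}$ is the union of closed $H$-orbits lying over $C$. Haar measure on $H$ induces an invariant measure $\mu$ on $M$. Unfolding each $\Gamma$-orbit in $S$ gives, for $F\ge0$,
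$$\int_Z\sum_{v\in S_z}F(z,v)\,dz=\int_{\mathcal V}\int_MF(xg_v^{-1},v)\,d\mu(x)\,dm(v).\tag{3}$$
Any other section may replace $g_v$ here.

Fix $\chi\in C_c^\infty(\mathbb D)$ with $\chi\ge0$ and $\int\chi\,\omega^n=1$. Taking $F=\int_{\mathbb D_v}\chi\,\omega^{n-1}$ and using (2) shows that $\mu(M)=d$. Write $\mathbf P=\mu/d$, with expectation $\mathbf E$.

The measure $m\{\|v\|\le T\}$ grows polynomially. So we can fix $\psi_0(v)=c_0\|v\|^{-A_0}$ such that $m_0=\psi_0m$ is a probability measure with $m_0\{\|v\|>T\}\lesssim1/T$. Define
$$\rho(z)=\sum_{v\in S_z}\psi_0(v),\qquad \nu_z=\frac1{\rho(z)}\sum_{v\in S_z}\psi_0(v)\,\delta_v .$$
Then $\int_Z\rho=d$, and for $\Omega\subset W$,
$$\rho(zg)\le\|g\|^{A_0}\rho(z),\qquad \nu_{zg}(\Omega)\le\|g\|^{2A_0}\nu_z(g\Omega).\tag{4}$$
Thus $\rho$ is everywhere finite and positive. It is smooth and $K$-invariant, and its first two derivatives are $O(\rho)$. Derivatives and $C^2$ norms on $Z$ refer to a fixed basis of $\mathfrak g$.

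Formula (3) has the following probabilistic form.

**Coupling.** *If $x\sim\mathbf P$ and $v\sim m_0$ are independent and $z=xg_v^{-1}$, then $z$ has law $\rho\,dz/d$, and the law of $v$ given $z$ is $\nu_z$.*

If $\|v\|\le2$ and $\rho(x)\le t$, then $\rho(z)\le At$. The last event has probability at most $At/\lambda$. Hence
$$\mathbf P(\rho\le t)\lesssim t/\lambda.\tag{5}$$

Put $N(z,\Omega)=\#(S_z\cap\Omega)$. Let $B(v,r)$ be the closed $\|\cdot\|$-ball in $\mathcal V$, and write $B_r=B(o,r)$ and $N_r(x)=N(x,B_r)$. We have the doubling estimate
$$\mathbf E\,[N_{Tr}/N_r]\lesssim T^A\qquad(0<r\le1\le T).\tag{6}$$
Indeed, by (3) the left side is at most a constant times
$$\frac1d\int_Z\ \sum_{v\in S_z\cap B_1}\frac{N(z,B(v,ATr))}{N(z,B(v,r/A))}\,dz .$$
A ball of radius $ATr$ is covered by $O(T^{\dim W})$ sets of diameter $r/A$. So each point counted in the numerators contributes $O(T^{\dim W})$ in total. All such points lie in $B_{2AT}$, and (6) follows from (3).

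## 3. Non-concentration near points

For $\xi\in\bigwedge^\ell W$, let $\xi^\flat$ be its component orthogonal to the $H_1$-fixed vectors. This projection is $H_1$-equivariant, because $H_1$ is closed under Euclidean adjoints. Put $K_1=K\cap H_1$.

For $R\ge2$, let $\sigma_R$ be the law of $h_1^{-1}h_2$, where $h_i=k_ia_Rk_i'$ and the four elements of $K_1$ are independent and Haar distributed. This law is symmetric and supported on $\{\|h\|\le R^4\}$.

**Lemma 3.** *There is $s\in(0,1)$ such that the following hold.*

*(a) For random $k\in K_1$ and $0<t<1$, the probability that $\|a_Rk\xi\|<tR\|\xi^\flat\|$ is $O(t^{2s})$.*

*(b) $\int\|h\xi\|^{-s}d\sigma_R(h)\lesssim R^{-s}\|\xi^\flat\|^{-s}$.*

*(c) For independent $x\sim\mathbf P$ and $h\sim\sigma_R$, the map $(x,h)\mapsto(xh,h^{-1})$ preserves the law. For $E\subset M$, the probability that both $x$ and $xh$ lie in $E$ is at least $\mathbf P(E)^2$.*

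*Proof.* (a) We may assume that $\xi=\xi^\flat$ is a unit vector. Let $\pi_+$ be the projection to the positive weight spaces of $a_R$. The weights are integers, so $\|a_Rk\xi\|\ge R\|\pi_+k\xi\|$.

Suppose that $\pi_+k\xi=0$ for all $k$. By the Iwasawa decomposition, the span of $H_1\xi$ has only nonpositive weights. Since $a_R$ has determinant one on this span, it acts trivially there. The elements $a_R$ normally generate $H_1$, so $\xi$ is fixed, a contradiction.

The functions $k\mapsto\|\pi_+k\xi\|^2$ therefore form a compact family of nonzero real analytic functions, in a finite-dimensional space, on the connected group $K_1$. At every point some derivative of bounded order is uniformly bounded below. The van der Corput sublevel set estimate now gives (a).

(b) Integrate (a) and its analogue for $a_R^{-1}$, and apply the results to $h_2$ and then to $h_1^{-1}$.

(c) The first claim follows from symmetry and invariance. Substituting $y=xh_1^{-1}$, the probability in the second claim becomes $\mathbf E_y[\operatorname{Prob}(yh_1\in E)^2]\ge\mathbf P(E)^2$. ∎

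The tangent space $T_o\mathcal V\cong V$ has no $H_1$-fixed vectors. So we can fix $r_0\in(0,1)$ such that
$$\|(v-o)^\flat\|\gtrsim\|v-o\|\qquad(v\in B_{r_0}).\tag{7}$$

**Lemma 4.** *For $0<r\le r_0$ and $0<\delta<1$, we have $\mathbf P(N_{\delta r}>1+\delta^cN_r)\lesssim\delta^c$.*

*Proof.* Put $F(x)=\sum(r/\|v-o\|)^s$, summed over $v\in S_x\cap B_r$ with $v\ne o$. Apply Lemma 3(b) and (7) to the points of $S_x$ in $B_r$, and the bound $\|h\|\le R^4$ to the others. This gives
$$\int F(xh)\,d\sigma_R(h)\le AR^{-s}F(x)+R^{4s}N_{R^4r}(x).$$
On the set $E=\{F>R^{5s}N_{R^4r}\}$, the right side is $O(R^{-s}F(x))$. By Lemma 3(c) and Markov's inequality,
$$\mathbf P(E)^2\le\operatorname{Prob}(x,xh\in E)\le2\operatorname{Prob}\big(x\in E,\ F(xh)\ge F(x)\big)\lesssim R^{-s}\,\mathbf P(E).$$
So $\mathbf P(E)\lesssim R^{-s}$. Together with (6), this gives $F\le R^AN_r$ outside a set of probability $O(R^{-s})$.

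Since $N_{\delta r}-1\le\delta^sF$, it remains to choose $R$ with $R^A=\delta^{-s/2}$. If this $R$ is less than $2$, the lemma is trivial. ∎

## 4. Non-concentration near subspaces

For a subspace $E\subset W$ put $E^\delta=\{\xi:\operatorname{dist}(\xi,E)<\delta\|\xi\|\}$. Then $g(E^\delta)\subset(gE)^{\|g\|^2\delta}$. The distance between two subspaces is the operator norm of the difference of their orthogonal projections. For $1\le\ell<\dim W$ put
$$Q_\ell(z,\delta)=\sup_{\dim E=\ell}\nu_z(E^\delta),\qquad \bar Q_\ell(\delta)=\frac1d\int_ZQ_\ell(z,\delta)\rho(z)\,dz.$$
The supremum can be taken over a countable dense family, so there are no measurability issues.

We will use an elementary fact:

$(*)$ If two $\ell$-dimensional subspaces $E,E'$ are at distance at least $\beta$, then $E^\delta\cap E'^{\,\delta}\subset(E'')^{A\delta/\beta}$ for some $E''$ of dimension $\ell-1$.

Take for $E''$ the orthogonal complement in $E$ of a top singular vector of the projection $E\to E'^\perp$.

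Put $\mathfrak h_v=\operatorname{Ad}(g_v)\operatorname{Lie}H_1$. Let $e(v,E)$ be the maximum of $\|Y\zeta\|$ over unit vectors $Y\in\mathfrak h_v$, where $\zeta$ is a unit Plücker vector of $E$.

**Lemma 5.** *There is $A_1$ with the following property. Let $T\ge2$, let $E$ be a nonzero proper subspace of $W$, and let $v,v'\in\mathcal V$ have norm at most $T$. If $\operatorname{dist}(v,E)$, $e(v,E)$ and $e(v',E)$ are all at most $T^{-A_1}$, then $\|v-v'\|<1/T$.*

*Proof.* We first show that for $v\ne o$, the algebra $\mathfrak l$ generated by $\mathfrak h_o$ and $\mathfrak h_v$ is $\mathfrak g$. The only line preserved by $\mathfrak h_v$ is $v$, so $\mathfrak l\not\subset\mathfrak h$. Bracketing with $\mathfrak h_o$ shows that $V_1=\{w:Y_w\in\mathfrak l\}$ is a nonzero real $H_1$-submodule of $V$.

If $\mathbb F=\mathbb R$, then $\mathfrak h=\mathfrak h_o\subset\mathfrak l$. Suppose that $\mathbb F=\mathbb C$. Then $\operatorname{Im}\langle\,,\rangle$ does not vanish on $V_1$. Otherwise $V_1$ would be a real form of $V$ and $SU(n-1,1)$ would embed in $O(V_1)$, which has smaller dimension. Since $[Y_w,Y_y]e_0=2i\operatorname{Im}\langle w,y\rangle e_0$, we again get $\mathfrak h\subset\mathfrak l$. In both cases, irreducibility of $V$ under $\mathfrak h$ gives $\mathfrak l=\mathfrak g$.

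Now minimize $\operatorname{dist}(v,E)+e(v,E)+e(v',E)$ over the compact set of triples with $\|v\|,\|v'\|\le T$ and $\|v-v'\|\ge1/T$. At a zero, $E$ would be $G$-invariant and contain $v$, so it would equal $W$. The minimum is therefore a positive, nonincreasing, semialgebraic function of $T$. Such a function is bounded below by a negative power of $T$. ∎

**Proposition 6.** *For $1\le\ell<\dim W$ and $\delta\ge1/\lambda$, we have $\bar Q_\ell(\delta)\lesssim\delta^c$ and $\mathbf E\,Q_\ell(x,\delta)\lesssim\delta^c$.*

*Proof.* The second bound follows from the first, by (4) and the coupling restricted to $\|v\|\le2$. We prove the first by induction on $\ell$. We may assume that $\delta$ is small. Let $(x,v,z)$ be as in the coupling, and put $T=\delta^{-\alpha}$ for a small constant $\alpha$.

*The case $\ell=1$.* We have
$$Q_1(z,\delta)^2\le\int\nu_z\big((\mathbb Rv)^{2\delta}\big)\,d\nu_z(v).$$
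Points of $\mathcal V$ have trace one, so $\mathcal V\cap(\mathbb Ro)^\beta\subset B_{A\beta}$ for small $\beta$. By (4), for $\|v\|\le T$ the integrand is $O(T^AN_{AT^2\delta}(x)/\rho(x))$.

Apply Lemma 4 with $r=r_0$, the bound $N_{r_0}\lesssim\rho$, and (5) with $t=\delta^{-1/2}$. For $\alpha\le1/4$ they give $N_{AT^2\delta}/\rho\lesssim\delta^c$ outside a set of probability $O(\delta^c)$, with $c$ independent of $\alpha$. So $\bar Q_1(\delta)^2\lesssim1/T+T^A\delta^c$, and we take $\alpha$ small.

*The inductive step.* Put $R=T^{A_2}$ and $\eta=T^{-A_3}$. The constants $A_2$, $A_3$ and $1/\alpha$ will be chosen large, in this order.

Call an $\ell$-dimensional subspace $E$ *rich for $z$* if $\nu_z(E^{\delta^{3/4}})\ge\eta$. Call $v$ *ambiguous for $z$* if it lies in the $\delta^{3/4}$-neighbourhoods of two rich subspaces at distance at least $\delta^{1/4}$. We claim that
$$\nu_z(\text{ambiguous points})\lesssim\eta^{-2}Q,\qquad Q:=Q_{\ell-1}(z,A\delta^{1/4}).\tag{8}$$
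This is trivial if $Q>\eta^2/10$. Otherwise take a maximal $\delta^{1/2}$-separated family $(E_i)$ of rich subspaces. By $(*)$, the pairwise intersections of their $\delta^{3/4}$-neighbourhoods have measure at most $Q$. By inclusion–exclusion, the family has fewer than $\lceil2/\eta\rceil$ members. An ambiguous point lies in $E_i^{2\delta^{1/2}}\cap E_j^{2\delta^{1/2}}$ for a pair at distance at least $\delta^{1/4}/2$. A second use of $(*)$ proves (8).

Choose $E(z)$ measurably with $\nu_z(E(z)^\delta)\ge Q_\ell(z,\delta)/2$. Let $p$ be the probability that $v\in E(z)^\delta$. It suffices to show that $p\lesssim\delta^c$.

Let $\xi=\xi(x,v)$ be a unit Plücker vector of $g_v^{-1}E(z)$, and let $h\sim\sigma_R$ be independent of $(x,v)$. Call $(x,v,h)$ *regular* if $v\in E(z)^\delta$ and the following hold:

1. $\|v\|\le T$ and $\nu_z(E(z)^\delta)\ge1/T$;
2. $v$ is not ambiguous for $z$;
3. $\|\xi^\flat\|\ge R^{-1/2}$;
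4. $\|h^{-1}\xi\|>2$.

For each condition, we bound the probability that $v\in E(z)^\delta$ and that this condition is the first to fail.

* For 1, it is $O(1/T)$.
* For 2, it is $O(\eta^{-2}\bar Q_{\ell-1}(A\delta^{1/4}))$, by (8).
* If 3 fails, then $e(v,E(z))\lesssim T^AR^{-1/2}$ and $\operatorname{dist}(v,E(z))\le T\delta$. For large $A_2$ and small $\alpha$, Lemma 5 shows that, for given $z$, any two such $v$ are less than $1/T$ apart. So the probability is at most $\bar Q_1(1/T)$.
* For 4, it is $O(R^{-s/2})$, by Lemma 3(b).

By induction, the sum of these bounds is $O(\delta^c)$ once $\alpha$ is small.

Put $\gamma=g_vhg_v^{-1}$ and $z'=xhg_v^{-1}=z\gamma$. By Lemma 3(c) for fixed $v$, followed by Jensen's inequality, we have $v\in E(z)^\delta\cap E(z')^\delta$ with probability at least $p^2$. The triples $(x,v,h)$ and $(xh,v,h^{-1})$ have the same law. So $p^2\lesssim\delta^c$ will follow once we show that they cannot both be regular.

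Suppose that they are. We have $\gamma v=v$ and $\|\gamma\|\le4T^2R^4$. For large $A_3$ and small $\alpha$, condition 1 and (4) show that $E(z)$ and $\gamma E(z')$ are both rich for $z$, and that $v$ lies in both $\delta^{3/4}$-neighbourhoods. By condition 2, these subspaces are within $\delta^{1/4}$ of each other. Writing $\xi'=\xi(xh,v)$ and applying $g_v^{-1}$, we get, for one choice of sign,
$$\Big\|\xi\mp\frac{h\xi'}{\|h\xi'\|}\Big\|\lesssim T^A\delta^{1/4}.$$
Apply $h^{-1}$ and multiply by $\|h\xi'\|$. For small $\alpha$ this yields
$$\|h^{-1}\xi\|\,\|h\xi'\|\le1+O\big((TR)^A\delta^{1/4}\big)\le2.$$
But both factors exceed $2$, by condition 4. This is a contradiction. ∎

## 5. Tubes

From now on $R=\lambda^{1/(D+1)}$. Let $A_4\ge1$ be a constant, to be specified in §7, and put $\Theta=a_RB_{A_4/R}$.

**Proposition 7.** *There is $\tau>0$, depending only on $G$, such that*
$$\mathbf P\big(N(x,\Theta)>R^{2-D-\tau}\rho(x)\big)\lesssim R^{-\tau}.$$

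*Proof.* Let $\beta=R^{-\alpha}$ with $0<\alpha<1/2$ small, and put $r=A_4/R$ and $\Theta'=\Theta\setminus B_\beta$.

*Step 1: removing $B_\beta$.* Write $x=yk^{-1}a_R^{-1}$ with independent $y\sim\mathbf P$ and $k\in K_1$. Then $x\sim\mathbf P$ and $S_x\cap\Theta=a_Rk(S_y\cap B_r)$.

By Lemma 4, outside a set of probability $O(\beta^c)$, at most $1+N_r(y)/4$ points of $S_y$ lie in $B_{\beta^{1/2}r}$. By (7) and Lemma 3(a), each other point of $S_y\cap B_r$ is sent into $B_\beta$ by $a_Rk$ with probability $O(\beta^c)$. By Markov's inequality, outside a set of probability $O(\beta^c)$ this happens to at most $N_r(y)/4$ of them. Then
$$N(x,\Theta)\le2+2N(x,\Theta').\tag{9}$$

*Step 2: rotating the tube.* We have $\Theta\subset[\Pi]$ for the ellipsoid $\Pi=a_R\{w\in V:|w|\le A/R\}$. This ellipsoid is bounded, has volume $O(R^{-D})$, and contains the ball of radius $R^{-2}$.

For $v\in\mathcal V$, let $p(v)$ be the probability that $kv\in\Theta'$ for random $k\in K\cap H$. If $p(v)>0$, then $v=[w]$ with
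$$\beta\lesssim|w|\lesssim1,\qquad|\langle w,w\rangle|\lesssim R^{-2}.$$
In particular $\|v\|\lesssim1$. By (1), $v\in E_0^{A/R^2}$, where $E_0$ is the hyperplane $\{\xi\in W:\operatorname{tr}(o\xi)=\operatorname{tr}\xi\}$.

Split $w=w'+w''$ along the positive and negative basis vectors. Both parts have norm comparable to $|w|$. If $kv\in\Theta'$, then $kw\in\Pi$ by injectivity of the chart. Hence
$$k(t'w'+t''w'')\in A\Pi\qquad\text{for }1\le t'\le2,\ |t''-t'|\le R^{-2}.$$
The orbit of $w$ under $K\cap H$ is open in the product of the spheres through $w'$ and $w''$. Polar coordinates therefore give $p(v)|w|^DR^{-2}\lesssim R^{-D}$, so that $p(v)\lesssim\beta^{-D}R^{2-D}$.

Both $\mathbf P$ and $\rho$ are invariant under $K\cap H$. By Proposition 6,
$$\mathbf E\,\frac{N(x,\Theta')}{\rho(x)}\lesssim\beta^{-D}R^{2-D}\,\mathbf E\,\nu_x\big(E_0^{A/R^2}\big)\lesssim\beta^{-D}R^{2-D-c},$$
with $c$ independent of $\alpha$. Choose $\alpha<c/(2D)$ and apply Markov's inequality and (9). The constant $2$ in (9) is harmless, because $\mathbf P(\rho\le R^D)\lesssim1/R$ by (5). ∎

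## 6. Large values of unipotent averages

This section does not involve $C$. Fix a smooth probability density $\chi_1$ supported in $[-\frac12,\frac12]$.

**Proposition 8.** *There are $Y_*\in\mathfrak g\setminus\mathfrak h$ and a one-parameter subgroup $(u_t)$ of $H$ with the following property. Put*
$$\tilde u_t=a_Ru_ta_R^{-1},\qquad\mathcal A\varphi(z)=\int\chi_1(t)\varphi(z\tilde u_t)\,dt.$$
*For $\varepsilon>0$, $0<\eta<1$ and smooth $f$ on $Z$ with $\|f\|_{C^2}\lesssim1$,*
$$\operatorname{vol}\{|\mathcal AY_*f|\ge\eta\}\lesssim_\varepsilon\eta^{-9}R^{-2+\varepsilon}\operatorname{vol}(\operatorname{supp}f).$$

*Proof for $\mathbb F=\mathbb C$.* Take $u_tw=w+it\langle w,e_+\rangle e_+$, $Y_*=Y_{e_+}$ and $Y'=Y_{-ie_-}$. Then $\tilde u_t=u_{R^2t}$, the element $Y_*$ commutes with $u_t$, and $\operatorname{Ad}(u_t)Y'=Y'+tY_*$.

Let $\pi$ be the regular representation on $L^2(Z)$. Integration by parts gives
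$$t\,\big(\pi(u_t)Y_*f,\,Y_*f\big)=\big(\pi(u_t)Y'f,\,Y_*f\big)+\big(\pi(u_t)f,\,Y'Y_*f\big).$$
So the matrix coefficient on the left is $O((1+|t|)^{-1}\operatorname{vol}(\operatorname{supp}f))$. It follows that $\|\mathcal AY_*f\|_2^2\lesssim R^{-2}\log R\cdot\operatorname{vol}(\operatorname{supp}f)$. Apply Chebyshev's inequality. ∎

For $\mathbb F=\mathbb R$ we need the following known estimate.

**Local smoothing.** *Let $\gamma$ be a smooth plane curve with nonvanishing curvature, $\chi_2$ a compactly supported smooth cutoff, and $\sigma<1/3$. The operator*
$$\Phi\longmapsto\Big((y,r)\mapsto\int\Phi(y+r\gamma(\theta))\chi_2(\theta)\,d\theta\Big)$$
*is bounded from $W^{-\sigma,6}_{\rm comp}(\mathbb R^2)$ to $L^6_{\rm loc}(\mathbb R^2\times(0,\infty))$.*

This is [BHS, Theorem 1.2] in dimension two with $p=6$. That theorem bounds on $L^6$ the Fourier integral operators with cinematic curvature and symbol of order less than $-1/6$. By stationary phase, our operator has symbol of order $-1/2$ and phases $y\cdot\xi+rh(\xi)$. Here $h$ is homogeneous of degree one with Hessian of rank one, which is the cinematic curvature condition.

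*Proof of Proposition 8 for $\mathbb F=\mathbb R$.* Consider the span of $e_0,e_+,e_-$ and the second negative basis vector. Identify it isometrically with $(M_2(\mathbb R),\det)$ by sending these vectors to $1$, $E_{12}$, $-2E_{21}$ and $\operatorname{diag}(1,-1)$.

The action $y\mapsto g_1yg_2^{-1}$ defines a homomorphism $SL_2(\mathbb R)^2\to G$ that maps the diagonal into $H$. The element $a_R$ is the diagonal image of $\operatorname{diag}(R^{1/2},R^{-1/2})$. Put $\mathsf n_t=\exp(tE_{12})$, $u_t=(\mathsf n_t,\mathsf n_t)$ and $Y_*=(E_{12},0)$. Then $\tilde u_t=u_{Rt}$.

For $g$ in a small fixed neighbourhood $\mathcal U$ of $1\in SL_2(\mathbb R)$, write $g(t)$ for the Möbius action. For $\Phi$ supported in $[-1,1]^2$ put $\mathcal R\Phi(g)=\int\Phi(t,g(t))\,dt$. We claim that
$$\|\mathcal R\Phi\|_{L^6(\mathcal U)}\lesssim_\sigma\|\Phi\|_{W^{-\sigma,6}}\qquad(0<\sigma<1/3).\tag{10}$$
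Change the second coordinate by $t'\mapsto1/(t'+2)$. The graph of $g$ becomes an arc of a hyperbola $y+r(\theta,1/\theta)$. The parameters $(y,r)$ are smooth coordinates on $\mathcal U$, equal to $((-2,0),1)$ at the identity, and $dt=r\,d\theta$. So (10) follows from local smoothing.

Fix $\chi_3\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac34,\frac34]$, and put
$$f_z(t,t')=\chi_1(t)\chi_3(t')\,f\big(z(\mathsf n_{Rt'},\mathsf n_{Rt})\big),\qquad\Phi_z=R^{-1}\partial_{t'}f_z.$$
Let $b(z)$ be the area of the set of $(t,t')\in[-1,1]^2$ with $z(\mathsf n_{Rt'},\mathsf n_{Rt})\in\operatorname{supp}f$. Then $\|\Phi_z\|_6\lesssim b(z)^{1/6}$ and $\|\Phi_z\|_{W^{-1,6}}\lesssim R^{-1}b(z)^{1/6}$. Also $\int_Zb=4\operatorname{vol}(\operatorname{supp}f)$. Interpolation and (10) give
$$\int_Z\|\mathcal R\Phi_z\|_{L^6(\mathcal U)}^6\,dz\lesssim_\sigma R^{-6\sigma}\operatorname{vol}(\operatorname{supp}f).\tag{11}$$

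For $g=(g_{ij})$ put $g_R=\begin{pmatrix}g_{11}&Rg_{12}\\ g_{21}/R&g_{22}\end{pmatrix}$. Direct multiplication gives
$$g_R\,\mathsf n_{Rt}=\mathsf n_{Rg(t)}\begin{pmatrix}(g_{21}t+g_{22})^{-1}&0\\ g_{21}/R&g_{21}t+g_{22}\end{pmatrix}.$$
If $g$ is within $c\eta$ of the identity, the last matrix is within $O(c\eta)$ of the identity. For small $c$ we therefore have
$$\big|\mathcal AY_*f(z(g_R,1))-\mathcal R\Phi_z(g)\big|\le\eta/2.$$
These $g$ form a set of measure $\gtrsim\eta^3$, and $z\mapsto z(g_R,1)$ preserves volume. Chebyshev's inequality and (11) give
$$\eta^3\operatorname{vol}\{|\mathcal AY_*f|\ge\eta\}\lesssim_\sigma\eta^{-6}R^{-6\sigma}\operatorname{vol}(\operatorname{supp}f).$$
Take $\sigma$ close to $1/3$. ∎

## 7. Almost invariance

**Proposition 9.** *For $Y\in\mathfrak g$ and smooth $f$ on $Z$,*
$$\Big|\int Yf\,d\mu\Big|\lesssim\lambda^{-c}\,d\,\|Y\|\,\|f\|_{C^2}.$$

*Proof.* The integral vanishes for $Y\in\mathfrak h$. Finitely many $H$-conjugates of $Y_*$ span $\mathfrak g/\mathfrak h$, and $\mu$ is $H$-invariant. So we may assume that $Y=Y_*$ and $\|f\|_{C^2}\le1$.

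Choose $A_4$ with $\|u_t\|\le A_4$ for $|t|\le\frac12$. Partition $M$ into the sets
$$M_j=\{x:2^j\le N(x,a_RB_{1/R})<2^{j+1}\},\qquad j\ge0.$$
For $x\in M_j$ and $|t|\le\frac12$ we have $N(x\tilde u_t,\Theta)\ge2^j$.

Put $\Lambda=R^{D-2+\tau}$. Fix a smooth function $\vartheta$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$, and set $f_j=f\cdot\vartheta(\rho/(2^j\Lambda))$. The derivatives of $\rho$ are $O(\rho)$, so $\|f_j\|_{C^2}\lesssim1$. Since $\int\rho=d$,
$$\sum_j2^j\operatorname{vol}(\operatorname{supp}f_j)\lesssim d/\Lambda.\tag{12}$$

Suppose that $x\in M_j$ and that $x\tilde u_t$ is outside the exceptional set of Proposition 7. Then $\rho(x\tilde u_t)\ge2^j\Lambda$, so $Y_*f=Y_*f_j$ at $x\tilde u_t$. By invariance of $\mu$,
$$\Big|\int Y_*f\,d\mu\Big|\le\sum_j\int_{M_j}|\mathcal AY_*f_j|\,d\mu+O(R^{-\tau}d).\tag{13}$$

For $0<\eta<1$ put
$$E_j=\{x\in M_j:|\mathcal AY_*f_j(x)|\ge2\eta\},\qquad\Xi=\{[w]:|a_R^{-1}w|\le c\eta/R\},$$
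with $c$ small. Then $m(\Xi)\gtrsim(\eta/R)^D$. Formula (3), with the section $[w]\mapsto\exp Y_w$, gives
$$\mu(E_j)\,m(\Xi)=\int_Z\#\{[w]\in S_z\cap\Xi:\ z\exp Y_w\in E_j\}\,dz.$$
Suppose that the integrand is nonzero at $z$, say $x=z\exp Y_w\in E_j$. This has two consequences.

* Conjugating by $a_R$ shows that $\exp(-Y_w)\Xi\subset a_RB_{1/R}$. So the integrand is less than $2^{j+1}$.
* We have $z\tilde u_t=x\tilde u_t\exp(-Y_{\tilde u_t^{-1}w})$, and $|\tilde u_t^{-1}w|\lesssim c\eta$ for $|t|\le\frac12$. So $|\mathcal AY_*f_j(z)|\ge\eta$.

Proposition 8 with $\varepsilon=\tau/2$, together with (12), now gives
$$\sum_j\mu(E_j)\lesssim\Big(\frac R\eta\Big)^D\eta^{-9}R^{-2+\tau/2}\,\frac d\Lambda=\eta^{-D-9}R^{-\tau/2}d.$$
Take $\eta=R^{-\tau/(2D+20)}$. Then the right side of (13) is $O(\eta d)$. ∎

For a function $\psi$ on $\mathcal V$ write $\hat\psi(z)=\sum_{v\in S_z}\psi(v)$. Thus $\hat\psi_0=\rho$.

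**Corollary 10.** *(a) For smooth $f$ on $Z$, $\big|\int_Zf\rho-\int f\,d\mu\big|\lesssim\lambda^{-c}d\,\|f\|_{C^2}$.*

*(b) For Lipschitz $\psi$ supported in a fixed compact subset of $\mathcal V$,*
$$\|\hat\psi-m(\psi)\rho\|_{L^1(Z)}\lesssim\lambda^{-c}d\,\|\psi\|_{\rm Lip}.$$

*Proof.* Join $1$ to $g_v^{-1}$ by a path whose length and matrix norms are $O(\|v\|^A)$. Apply Proposition 9 to the translates of $f$ along this path. This gives
$$\Big|\int f(xg_v^{-1})\,d\mu(x)-\int f\,d\mu\Big|\lesssim\min(1,\lambda^{-c}\|v\|^A)\,d\,\|f\|_{C^2}.$$
The integral of the right side against $m_0$ is $O(\lambda^{-c}d\|f\|_{C^2})$, with a smaller $c$. By (3), this proves (a).

For (b), assume that $\|\psi\|_{\rm Lip}\le1$ and put $\psi'=\psi-m(\psi)\psi_0$. Then $m(\psi')=0$ and $|\psi'|\lesssim\psi_0$. The same argument gives
$$\Big|\int_Zf\hat\psi'\Big|\lesssim\lambda^{-c}d\,\|f\|_{C^2}.$$
Take for $f$ the convolution of $\operatorname{sign}\hat\psi'$ with a smooth bump of radius $\beta$ in $G$, so that $\|f\|_{C^2}\lesssim\beta^{-2}$. By (3), translating $\hat\psi'$ by an element of size $\beta$ changes it by $O(\beta d)$ in $L^1$. Hence $\|\hat\psi'\|_1\lesssim(\beta+\lambda^{-c}\beta^{-2})d$. Take $\beta=\lambda^{-c/3}$. ∎

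## 8. Proofs of the main results

### Theorem 1(a)

For $u\ne v$ put $J(u,v)=\int_{\mathbb D_u\cap\mathbb D_v}\chi\,\omega^{n-2}$, and put $J(u,u)=0$. Unfolding gives the first identity below, and two applications of (2) give the second:
$$I(C)=\int_Z\sum_{u,v\in S_z}J(u,v)\,dz,\qquad\iint J\,dm\,dm=1.$$
The kernel $J$ is nonnegative and supported in $\mathcal K\times\mathcal K$ for a fixed compact set $\mathcal K$. Off the diagonal it is a smooth, compactly supported function of the positive definite plane spanned by $u$ and $v$. So $J$ is bounded, and its derivative is $O(\|u-v\|^{-1})$.

Given a small $\beta$, choose $O(\beta^{-D})$ functions $\psi_i\ge0$, $i\ge1$, with supports of diameter at most $\beta$ and with $\|\psi_i\|_{\rm Lip}\lesssim1/\beta$. We require that $\sum\psi_i\le1$, with equality on $\mathcal K$. Let $J_{ij}$ be the infimum of $J$ on $\operatorname{supp}\psi_i\times\operatorname{supp}\psi_j$. Treating the pairs with $\|u-v\|\le\beta^{1/2}$ separately, we get
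$$I(C)\ge\int_Z\sum_{i,j}J_{ij}\hat\psi_i\hat\psi_j,\qquad\sum_{i,j}J_{ij}\,m(\psi_i)m(\psi_j)\ge1-O(\beta^{1/2}).$$

Let $\mathcal G\subset Z$ be the set where $\sum_i|\hat\psi_i-m(\psi_i)\rho|\le\beta\rho$. On $\mathcal G$ the integrand above is at least $(1-O(\beta^{1/2}))\rho^2$, and elsewhere it is nonnegative. By Corollary 10(b),
$$\int_{Z\setminus\mathcal G}\rho\lesssim\beta^{-D-2}\lambda^{-c}d.$$
Taking $\beta$ to be a small negative power of $\lambda$, we obtain
$$I(C)\ge(1-A\lambda^{-c})\int_{\mathcal G}\rho^2,\qquad\int_{\mathcal G}\rho\ge(1-A\lambda^{-c})\,d.\tag{14}$$
Since $Z$ has volume $\operatorname{vol}X$, the Cauchy–Schwarz inequality proves (a).

### Theorem 1(b)

The upper bound is the Hodge index inequality. The lower bound follows from (a) and the inequality
$$\bar C^2\cdot L^{n-2}\ge I(C)-d/2,\tag{15}$$
which we now prove for every value of $\lambda$.

The invariant Chern form of the canonical bundle of $\mathbb D_v$ is $(1-\theta)\omega$, where $\theta=1/(n+1)$ for $\mathbb F=\mathbb C$ and $\theta=1/n$ for $\mathbb F=\mathbb R$. So the normal bundle has Chern form $-\theta\omega$, with $\theta\le\frac12$.

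Suppose that $X$ is compact. The normalization of $C$ is smooth and immersed. The pullback of $\mathcal O(C)$ to it is the normal bundle twisted by the intersections with the other local branches. Hence $C^2\cdot L^{n-2}=I(C)-\theta d$.

Now suppose that $n=2$ and that $X$ has cusps. Let the components of the normalization of $\bar C$ have genera $g_i$, and let $p$ be the number of their points lying over $\Delta$. Then $p\le\Delta\cdot\bar C$, and Gauss–Bonnet gives $\sum(2g_i-2)+p=(1-\theta)d$. The singularities of $C$ inside $X$ contribute $I(C)$ to $2\delta(\bar C)$, where $\delta(\bar C)$ is the total delta invariant. Since $K_{\bar X}\cdot\bar C=d-\Delta\cdot\bar C$, adjunction gives
$$\bar C^2=2\delta(\bar C)+(\Delta\cdot\bar C-p)-\theta d\ge I(C)-\theta d.$$
This proves (15), and hence (b).

### Theorem 1(c)

By (15) and the Hodge index inequality, $I(C)\le(1+1/\lambda)\lambda^2\operatorname{vol}X$. Combining this with (14) gives
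$$\int_Z(1_{\mathcal G}\,\rho-\lambda)^2=\int_{\mathcal G}\rho^2-2\lambda\int_{\mathcal G}\rho+\lambda^2\operatorname{vol}X\lesssim\lambda^{2-c}\operatorname{vol}X.$$
With (14) again, $\|\rho-\lambda\|_{L^1(Z)}\lesssim\lambda^{-c/2}d$. Corollary 10(a) then gives, for smooth $f$ on $Z$,
$$\Big|\frac1d\int f\,d\mu-\frac1{\operatorname{vol}X}\int_Zf\Big|\lesssim\lambda^{-c}\|f\|_{C^2}.$$
For $K$-invariant $f$ this is (c).

We assumed throughout that $\lambda$ exceeds a constant. For the remaining $\lambda\ge1$, all three statements follow from $I(C)\ge0$, (15) and the Hodge index inequality after enlarging $A$. ∎

### Corollary 2

Choose $B\ge1$ with $AB^{-\kappa}\le\frac12$. If $\lambda\ge B$, Theorem 1(b) gives $\bar C^2\cdot L^{n-2}\ge d^2/(2L^n)$. If $\lambda<B$, then (15) gives $\bar C^2\cdot L^{n-2}\ge-BL^n$. This proves (a).

A smooth divisor has $I(C)=0$, so (b) follows from Theorem 1(a).

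For (c), part (a) shows that an upper bound on $\bar C^2$ bounds $d$. There are only finitely many Shimura curves of bounded volume [MT, Corollary 2.3]. ∎
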